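\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand\go{G^{(0)}}
\newcommand\Iso{\operatorname{Iso}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Aa{\mathcal{A}}
\newcommand\Hh{\mathcal{H}}
\newcommand\Kk{\mathcal{K}}
\newcommand\Mm{\mathscr{M}}
\newcommand\Xx{\mathscr{X}}
\newcommand\ess{\mathrm{ess}}
\newcommand\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand\labelenumi{\textnormal{(\alph{enumi})}}

\begin{document}

\title[Amenable isotropy and ideals]{Amenable isotropy and ideals in $C^*$-algebras of \'etale groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
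The interior of the isotropy of a Hausdorff \'etale groupoid $G$ is known to detect ideals in $C^*_r(G)$. We prove that ideals are already detected by an open subgroupoid $H$ of the isotropy that is generically amenable. One $H$ serves for all twists, no countability is needed, and the result extends to essential algebras of non-Hausdorff groupoids and to Fell bundles. In particular, every nonzero ideal in the reduced $C^*$-algebra of a discrete group meets the $C^*$-algebra of one fixed amenable subgroup, and every nonzero ideal in a reduced crossed product by a discrete group meets the crossed product by some amenable subgroup. We prove that $H$ is amenable whenever $G$ is Hausdorff and $C^*_r(G)$ is exact. We show by examples that in general no amenable open subgroupoid detects ideals, and that amenable subgroups need not separate ideals, even for exact groups.
\end{abstract}

\maketitle

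\section{Introduction}

A $C^*$-subalgebra $M$ of a $C^*$-algebra \emph{detects ideals} if it has nonzero intersection with every nonzero ideal. Equivalently, every representation that is faithful on $M$ is faithful. The Cuntz--Krieger uniqueness theorem and its many descendants exhibit such subalgebras, and the smaller and more tractable $M$ is, the more such a theorem says.

Brown, Nagy, Reznikoff, Sims and Williams \cite[Theorem~3.1(b)]{BNRSW} proved a uniqueness theorem for every second-countable locally compact Hausdorff \'etale groupoid $G$: the reduced $C^*$-algebra of the interior $\Iso(G)^\circ$ of the isotropy detects ideals in $C^*_r(G)$. Armstrong \cite{Arm} extended this to twists. Starling \cite{Sta} and Eagle, Goerke and Laca \cite{EGL} replaced $\Iso(G)^\circ$ by open subgroupoids which contain, up to conjugacy, the isotropy groups over a dense set of units. Christensen and Neshveyev \cite[Section~4]{CN} obtained criteria of this kind from their theory of isotropy fibres of ideals, and allowed non-Hausdorff groupoids that are covered by countably many open bisections; see also \cite{Sta2}. These results pass the problem on to the isotropy groups, which can be arbitrary. When $G$ is a group, the subalgebra of \cite{BNRSW} is all of $C^*_r(G)$.

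The theory of $C^*$-simplicity suggests that only amenable isotropy should matter. Kalantar and Kennedy \cite{KK}, Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO} and Kennedy \cite{Ken} traced every failure of simplicity of a reduced group $C^*$-algebra to an amenable subgroup. For groupoids, Borys \cite{Bor} and Kennedy, Kim, Li, Raum and Ursu \cite{KKLRU} studied in the same spirit when $C_0(\go)$ detects ideals. Bray and Kennedy \cite{BK} and Boldrini \cite{Bol} have recently characterised simplicity in terms of $C^*$-simplicity of isotropy groups. This work decides whether there are ideals that $C_0(\go)$ misses, rather than where such ideals can be seen. The closest result that we know on the second question is due to Brix, Bruce, Li and Scarparo \cite[Theorem~3.1]{BBLS}: each \emph{maximal} ideal of a reduced group $C^*$-algebra is induced from the stabiliser of a point in the Furstenberg boundary.

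Our main result, Theorem~\ref{thm:main}, is that $\Iso(G)^\circ$ can always be replaced by a \emph{generically amenable} open subgroupoid $H\subseteq\Iso(G)^\circ$. For second-countable $G$ this means that the group $H_u$ is amenable for a comeagre set of units $u$. The same $H$ works for every twist. We need no countability hypothesis, and $G$ need not be Hausdorff if the reduced algebra is replaced by the essential one. The theorem can also be applied to any open subgroupoid already known to detect ideals, and so it refines the uniqueness theorems listed above. Theorem~\ref{thm:fell} is a version for arbitrary Fell bundles.

As far as we know the result is new even for a discrete group $\Gamma$. In that case every nonzero ideal of $C^*_r(\Gamma)$ meets the nuclear subalgebra $C^*(\Gamma_y)$, where $y$ is any point of the Furstenberg boundary. More generally, for any action of $\Gamma$ on a $C^*$-algebra $A$, every nonzero ideal of $A\rtimes_r\Gamma$ meets $A\rtimes\Lambda$ for some finitely generated amenable subgroup $\Lambda$. This reduces the $\ell^1$-ideal intersection problem of Austad and Raum \cite{AR} to amenable groups.

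The proof in \cite{BNRSW} rests on unique extension of states, which is not available for subalgebras as small as ours. We use instead a relative form of Powers averaging \cite{Pow}. Averaging down to the scalars or to $C(\go)$ has been derived from boundary actions in \cite{Haa, Ken, AU, KKLRU}. The new point is that the bisections which cannot be averaged away are conjugated, by the same average, into one fixed subgroupoid $H$.

We then ask how much further the theorem can go. One would like $H$ to be amenable outright. For Hausdorff $G$ we prove that it is if $C^*_r(G)$ is exact, or if $G$ is a transformation groupoid. But we construct a Hausdorff \'etale groupoid over the Cantor set in which \emph{every} open subgroupoid that detects ideals contains nonabelian free groups. So the word ``generically'' cannot be dropped. One would also like amenable subgroups to tell any two ideals apart. We show that this fails for an exact group acting on a tree.

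\smallskip

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:uniqueness} contains the uniqueness theorems and their consequences for groups and crossed products. In Section~\ref{sec:amenable} we give the sufficient conditions for amenability of $H$ and the two examples.

\section{Preliminaries}\label{sec:prelim}

An \emph{\'etale groupoid} is a topological groupoid $G$ whose range and source maps $r,s$ are local homeomorphisms. We impose no separation or countability axioms unless we say so. We call $G$ \emph{locally compact} if $\go$ is locally compact and Hausdorff. We write $G_u=s^{-1}(u)$, and call a subgroupoid \emph{wide} if it contains $\go$. If $B$ is an open bisection and $r(\eta)\in s(B)$, we identify the set $B\eta$ with its only element. For $u\in s(B)$ we put $B\cdot u=r(Bu)$.

Let $G$ be locally compact and let $H\subseteq\Iso(G)^\circ$ be a wide open subgroupoid. Given open bisections $B_1,\dots,B_k\subseteq H$ and $\eps>0$, consider the set of $u\in\bigcap_j s(B_j)$ for which some finitely supported probability measure $\mu$ on $H_u$ satisfies
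\begin{equation}\label{eq:reiter}
\sum_{j=1}^k\|B_j\mu-\mu\|_1<\eps .
\end{equation}
This set is open. Indeed, choose an open bisection $S_\alpha\subseteq H$ through each $\alpha\in H_u$. For $v$ near $u$ we have $B_jS_\alpha v=S_{B_j\alpha}v$ for all $j$ and all $\alpha\in\supp\mu$, and then the image of $\mu$ under $\alpha\mapsto S_\alpha v$ also satisfies \eqref{eq:reiter}. We call $H$ \emph{generically amenable} if this set is always dense in $\bigcap_j s(B_j)$. If $G$ is second countable, then by Reiter's criterion and Baire's theorem this holds exactly when $H_u$ is amenable for a comeagre set of $u$.

We next recall some facts about Fell bundles; see \cite[Sections~2, 4 and~7]{KM}. Let $\Aa=(A_\gamma)_{\gamma\in G}$ be an upper semicontinuous Fell bundle, not necessarily saturated, over a locally compact \'etale groupoid $G$. For an open bisection $B$, let $\Aa(B)$ be the space of continuous sections over $B$ that vanish at infinity, extended by zero to $G$. We call such sections \emph{homogeneous}. Each $\Aa(B)$ is a Hilbert bimodule over the $C^*$-algebra $A=\Aa(\go)$.

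The spectrum $\widehat A$ is a Baire space, and $\rho\mapsto\|\rho(a)\|$ is lower semicontinuous for each $a\in A$. Every irreducible representation $(\rho,\Hh_\rho)$ factors through one fibre $A_{q(\rho)}$, and $q:\widehat A\to\go$ is continuous. For $\gamma\in G_{q(\rho)}$, the Hilbert space $\Kk_{(\gamma,\rho)}=A_\gamma\otimes_\rho\Hh_\rho$ is either zero or carries an irreducible representation $\gamma\rho$ of $A$. The \emph{dual groupoid} is
\[
\widehat G=\{(\gamma,\rho):\Kk_{(\gamma,\rho)}\ne0\}\subseteq G\times\widehat A,\qquad s(\gamma,\rho)=\rho,\quad r(\gamma,\rho)=\gamma\rho .
\]
It is an \'etale groupoid with unit space $\widehat A$. This is our reason for allowing arbitrary unit spaces. An open bisection $B\subseteq G$ gives an open bisection $\widehat B=\{(\gamma,\rho)\in\widehat G:\gamma\in B\}$.

Homogeneous sections act by left multiplication on $\Kk=\bigoplus_{\eta\in\widehat G}\Kk_\eta$, and $C^*_r(\Aa)$ is their closed span. For $D\subseteq\widehat G$ we write $P_D$ for the projection onto $\bigoplus_{\eta\in D}\Kk_\eta$. The \emph{support} of $n\in\Aa(B)$ is the open bisection
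\[
S=\{(\gamma,\rho)\in\widehat B:\rho(n^*n)\neq0\}.
\]
The operator $n$ is nonzero on $\Kk_\eta$ exactly when $r(\eta)\in s(S)$, and then it maps $\Kk_\eta$ into $\Kk_{S\eta}$. So the support of $n^*$ is $S^{-1}$, and the support of a product lies in the product of the supports. For an open subgroupoid $H\subseteq\widehat G$, the homogeneous sections with support in $H$ therefore have as their closed span a $C^*$-subalgebra $M_H$ of $C^*_r(\Aa)$.

For $\rho\in\widehat A$ and $a\in C^*_r(\Aa)$, let $E_\rho(a)$ be the compression of $a$ to the summand $\Hh_\rho$ indexed by the unit $\rho$. Thus $E_\rho(n)=\rho(n(q(\rho)))$ for homogeneous $n$. The compression of $a$ to any $\Kk_\eta$ is unitarily equivalent to $E_{r(\eta)}(a)$. An element $a$ is \emph{singular} if $\{\rho:E_\rho(a^*a)\neq0\}$ is meagre. The singular elements form an ideal, and the quotient by it is the \emph{essential algebra} $C^*_\ess(\Aa)$. If $G$ is Hausdorff, then $E_\rho=\rho\circ E$ for the faithful conditional expectation $E$ onto $A$, and so $C^*_\ess(\Aa)=C^*_r(\Aa)$.

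If $\Aa$ is the line bundle of a twist $\Sigma$, then $\widehat G=G$ and $E_u$ is evaluation at $u$. In this case $M_H$ is the canonical copy of $C^*_r(H,\Sigma)$ in $C^*_r(G,\Sigma)$, and its image in $C^*_\ess(G,\Sigma)$ is $C^*_\ess(H,\Sigma)$.

Finally, if $J$ is an ideal and $M$ is a $C^*$-subalgebra of a $C^*$-algebra, then
\begin{equation}\label{eq:dist}
\dist(c,J\cap M)=\dist(c,J)\qquad\text{for all }c\in M,
\end{equation}
because injective homomorphisms are isometric.

\section{A sharper uniqueness theorem}\label{sec:uniqueness}

The following theorem contains \cite[Theorem~3.1(b)]{BNRSW} and its twisted version in \cite{Arm}.

\begin{thm}\label{thm:main}
Let $G$ be a locally compact \'etale groupoid. There is a generically amenable open subgroupoid $H$, with $\go\subseteq H\subseteq\Iso(G)^\circ$, such that the following hold for every twist $\Sigma$ over $G$.
\begin{enumerate}
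\item If $G$ is Hausdorff, then a homomorphism of $C^*_r(G,\Sigma)$ is injective if and only if it is injective on $C^*_r(H,\Sigma)$.
\item In general, a homomorphism of $C^*_\ess(G,\Sigma)$ is injective if and only if it is injective on $C^*_\ess(H,\Sigma)$.
\end{enumerate}
\end{thm}

For Fell bundles we need a form of generic amenability that makes sense in any \'etale groupoid $G$. Let $\Mm$ be the weak$^*$-compact convex set of \emph{means} on $G$. These are the states of $\ell^\infty(G)$, which we also regard as finitely additive probability measures on all subsets of $G$. For $u\in\go$ put
\[
\Mm_u=\{m\in\Mm: m(r^{-1}(U))=1\text{ for every open }U\ni u\}.
\]
An open bisection $B$ acts on finitely additive measures by $(Bm)(D)=m(B^{-1}D)$, and $(BB')m=B(B'm)$. If $m\in\Mm_u$ and $u\in s(B)$, then $Bm$ lies in $\Mm_{B\cdot u}$ and depends only on $\gamma=Bu$. We denote it by $\gamma m$. A wide open subgroupoid $H$ \emph{has local invariant means} if for each $u\in\go$ there is $m\in\Mm_u$ with $\gamma m=m$ for all $\gamma\in H_u$.

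\begin{thm}\label{thm:fell}
Let $\Aa$ be a Fell bundle over a locally compact \'etale groupoid $G$. There is a wide open subgroupoid $H\subseteq\widehat G$ with local invariant means such that the image of $M_H$ detects ideals in $C^*_\ess(\Aa)$.
\end{thm}

Both theorems come from one combinatorial property. Let $H$ be a wide open subgroupoid of an \'etale groupoid $G$. We say that $G$ has the \emph{Powers property relative to $H$} if the following holds. Given open bisections $B_1,\dots,B_k$, a nonempty open set $U\subseteq\go$ and $\eps>0$, there are a set $D\subseteq G$ and open bisections $T_1,\dots,T_N$, not necessarily distinct, with a common nonempty source $V$ and with ranges in $U$, such that
\begin{itemize}
\item[(P1)] for each $\eta\in r^{-1}(V)$, at most $\eps N$ indices $i$ satisfy $T_i\eta\notin D$; and
\item[(P2)] for each $j$, either $B_jD\cap D=\emptyset$, or $T_i^{-1}B_jT_i\subseteq H$ for all $i$.
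\end{itemize}

We will find $H$ by means of a boundary. Put
\[
\Xx=\{(u,m):u\in\go,\ m\in\Mm_u\}\subseteq\go\times\Mm .
\]
This set is closed, because its complement is the union of the open sets $U\times\{m:m(r^{-1}(U))<1\}$. Since $\Mm$ is compact, the projection $p:\Xx\to\go$ is a closed map. It is onto because $\delta_u\in\Mm_u$. The groupoid acts on $\Xx$ by $\gamma(s(\gamma),m)=(r(\gamma),\gamma m)$. Each open bisection $B$ then acts as a homeomorphism $p^{-1}(s(B))\to p^{-1}(r(B))$ that is affine on fibres. For $C\subseteq\Xx$ we write $C_u=\{m:(u,m)\in C\}$; this is compact if $C$ is closed.

The first lemma adapts the classical construction of a boundary from an irreducible affine flow \cite[Chapter~III]{Gla}. For compact Hausdorff unit spaces, related boundaries appear in \cite{Bor, KKLRU}.

\begin{lemma}\label{lem:boundary}
Let $G$ be an \'etale groupoid. There is a closed invariant set $Z\subseteq\Xx$ with $p(Z)=\go$ and the following property. For every nonempty relatively open $W\subseteq Z$ and every $\eps>0$, there are open bisections $T_1,\dots,T_N$ with a common nonempty source $V$ such that
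\begin{equation}\label{eq:contract}
\#\{i:T_iz\notin W\}\le\eps N\qquad\text{for all }z\in Z\cap p^{-1}(V).
\end{equation}
\end{lemma}

\begin{proof}
By Zorn's lemma and compactness of the fibres, there is a set $C$ that is minimal among the closed invariant subsets of $\Xx$ all of whose fibres are nonempty and convex. Let $Z$ be the closure of the set of pairs $(u,m)$ with $m$ extreme in $C_u$. Then $Z$ is invariant and $p(Z)=\go$.

Given $W$, choose $(u,m)\in W$ with $m$ extreme in $C_u$, and open sets $U\ni u$ and $O\ni m$ with $Z\cap(U\times O)\subseteq W$. By Milman's theorem, $m$ is not in the closed convex hull of $C_u\setminus O$. So there is a real-valued $f\in\ell^\infty(G)$ with $m(f)>0$ and $\nu(f)<0$ for all $\nu\in C_u\setminus O$. The image under $p$ of the closed set $\{(w,\nu)\in C:\nu(f)\ge0,\ \nu\notin O\}$ is closed and misses $u$. After shrinking $U$ we therefore have
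\begin{equation}\label{eq:slice}
\nu(f)<0\qquad\text{whenever }w\in U\text{ and }(w,\nu)\in Z\setminus W.
\end{equation}
Rescale $f$ so that $\sup\{\nu(f):w\in U,\ \nu\in C_w\}=1$.

The set $\{(w,\nu)\in C:w\in U,\ \nu(f)>1-\eps\}$ is nonempty and open in $C$. The complement $C'$ in $C$ of its saturation is thus a proper closed invariant subset. Its fibres
\[
C'_v=\{\nu\in C_v:(\gamma\nu)(f)\le1-\eps\text{ for all }\gamma\in G_v\cap r^{-1}(U)\}
\]
are convex. By minimality, $C'_v=\emptyset$ for some $v$. By compactness of $C_v$, there are finitely many $\gamma\in G_v\cap r^{-1}(U)$ such that the maximum of the continuous affine functions $\nu\mapsto(\gamma\nu)(f)$ exceeds $1-\eps$ throughout $C_v$. By the minimax theorem, so does some convex combination of them, and we may take its coefficients rational. Allowing repetitions, we obtain $\gamma_1,\dots,\gamma_N\in G_v\cap r^{-1}(U)$ with
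\[
\frac1N\sum_{i=1}^N(\gamma_i\nu)(f)>1-\eps\qquad\text{for all }\nu\in C_v .
\]
Every summand is at most $1$. So by \eqref{eq:slice}, for $\nu\in Z_v$ at most $\eps N$ of the points $\gamma_i(v,\nu)$ lie outside $W$.

Choose open bisections $T_i\ni\gamma_i$ with a common source $V$. The set $\Omega$ of $z\in Z\cap p^{-1}(V)$ that satisfy the inequality in \eqref{eq:contract} is open in $Z$ and contains $\{v\}\times Z_v$. To finish, replace $V$ by the open neighbourhood $\go\setminus p(Z\setminus\Omega)$ of $v$, and restrict the $T_i$ accordingly.
\end{proof}

\begin{prop}\label{prp:powers}
Every \'etale groupoid $G$ has the Powers property relative to some wide open subgroupoid $H$ with local invariant means.
\end{prop}

\begin{proof}
Take $Z$ from Lemma~\ref{lem:boundary}. By Zorn's lemma there is a set $Y$ that is minimal among the closed subsets of $Z$ that project onto $\go$. It need not be invariant; for a group it is a single point. If $\Omega\subseteq Y$ is nonempty and relatively open, then by minimality
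\[
\Omega^\flat:=\go\setminus p(Y\setminus\Omega)
\]
is a nonempty open set. It satisfies $Y\cap p^{-1}(\Omega^\flat)\subseteq\Omega$, and hence $\Omega^\flat\subseteq p(\Omega)$. Let $H$ be the interior of
\[
K=\{\gamma\in G:\gamma m=m\text{ for all }m\in Y_{s(\gamma)}\}.
\]

We claim that $Y_{r(\gamma)}=Y_{s(\gamma)}$ for $\gamma\in H$. Let $B\subseteq H$ be an open bisection. Then
\begin{equation}\label{eq:overlap}
V\cap B\cdot V\ne\emptyset\qquad\text{for every nonempty open }V\subseteq s(B),
\end{equation}
because for $v\in V$ and $m\in Y_v$ the mean $m=Bm$ gives full mass to both $r^{-1}(V)$ and $r^{-1}(B\cdot V)$. Now let $(u,m)\in Y$ with $u\in s(B)$, and let $U\subseteq s(B)$ and $O$ be open neighbourhoods of $u$ and $m$. Applying \eqref{eq:overlap} to $V=(Y\cap(U\times O))^\flat$ gives $v\in B\cdot U$ with $\emptyset\ne Y_v\subseteq O$. Since $Y$ is closed, $(B\cdot u,m)\in Y$. Condition \eqref{eq:overlap} passes from $B$ to $B^{-1}$, so the same argument gives the reverse inclusion, and the claim follows. By the claim, the open sets $H^{-1}$ and $HH$ lie in $K$, and hence in $H$. So $H$ is a wide open subgroupoid. It has local invariant means, since $H_u$ fixes each element of $Y_u$.

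Now fix $B_1,\dots,B_k$, $U$ and $0<\eps<1/2$. There is a nonempty relatively open set $W\subseteq Z\cap p^{-1}(U)$ such that each $j$ satisfies one of the following:
\begin{itemize}
\item[(i)] $B_jW\cap W=\emptyset$;
\item[(ii)] $p(W)\subseteq s(B_j)$, and $B_jm=m$ for all $(u,m)\in W$.
\end{itemize}
Both conditions survive shrinking $W$, so we can treat one $j$ at a time. If $W$ misses $p^{-1}(s(B_j))$, then (i) holds. Otherwise replace $W$ by $W\cap p^{-1}(s(B_j))$. If (ii) then fails at $(u,m)$, choose disjoint open sets $O\ni m$ and $O'\ni B_jm$. The set $\{(w,\nu)\in W:\nu\in O,\ B_j\nu\in O'\}$ satisfies (i).

Apply Lemma~\ref{lem:boundary} to $W$ and $\eps$. Pick $y\in Y\cap p^{-1}(V)$, and discard the indices $i$ with $T_iy\notin W$. More than half of the indices remain, so \eqref{eq:contract} holds for the remaining family with $2\eps$ in place of $\eps$. The set
\[
\Omega=\{z\in Y\cap p^{-1}(V):T_iz\in W\text{ for all }i\}
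\]
is open in $Y$ and contains $y$. Replace $V$ by $\Omega^\flat$ and restrict the $T_i$. We now have
\begin{equation}\label{eq:allY}
T_i(v,m)\in W\qquad\text{for all }i,\text{ all }v\in V\text{ and all }m\in Y_v .
\end{equation}
In particular $r(T_i)\subseteq U$.

Choose a point $z_u\in Z\cap p^{-1}(u)$ for every unit $u$, and put
\[
D=\{\eta\in G:\eta z_{s(\eta)}\in W\}.
\]
Then \eqref{eq:contract}, applied to $z=\eta z_{s(\eta)}$, gives (P1) with $2\eps$ in place of $\eps$. If $j$ satisfies (i), then $B_jD\cap D=\emptyset$. If $j$ satisfies (ii), then \eqref{eq:allY} shows that
\[
T_i^{-1}B_jT_im=T_i^{-1}T_im=m\qquad\text{for all }v\in V\text{ and }m\in Y_v.
\]
So the open bisection $T_i^{-1}B_jT_i$ lies in $K$, and hence in $H$. This proves (P2).
\end{proof}

The next proposition takes the place of the compression argument of \cite{BNRSW}. The norm estimate in its proof is the one introduced by Powers \cite{Pow}.

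\begin{prop}\label{prp:average}
Let $\Aa$ be a Fell bundle over a locally compact \'etale groupoid $G$, and suppose that $\widehat G$ has the Powers property relative to $H$. If an ideal $J$ of $C^*_r(\Aa)$ contains a nonsingular element, then so does $J\cap M_H$.
\end{prop}

\begin{proof}
After scaling, we have a positive $a\in J$ such that $\{\rho:\|E_\rho(a)\|>3\}$ is not nowhere dense. Choose a positive element $f=\sum_{j=1}^kn_j$, with $n_j\in\Aa(B_j)$, such that $\|a-f\|<1/2$. The open sets $O_j=q^{-1}(B_j\cap\go)$ have nowhere dense boundaries. So there is $\rho_0$ outside all of these boundaries with $\|E_{\rho_0}(f)\|>2$. For each $j$ with $\rho_0\in O_j$, multiply $n_j$ by a function in $C_c(B_j\cap\go)$ that equals $1$ near $q(\rho_0)$. Let $f_0\in A$ be the sum of these products. There is then an open neighbourhood $U$ of $\rho_0$ such that
\begin{equation}\label{eq:f0}
\rho(f_0)=E_\rho(f)\ge0\quad\text{and}\quad\|\rho(f_0)\|>2\qquad\text{for all }\rho\in U.
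\end{equation}
Choose $\eps>0$ with $2\sqrt\eps\sum_j\|n_j\|<1/2$. The Powers property for $\widehat B_1,\dots,\widehat B_k$, $U$ and $\eps$ gives $T_1,\dots,T_N$, $V$ and $D$.

Fix $\sigma\in V$ and a unit vector $\xi\in\Hh_\sigma$. We claim that for each $i$ there is a homogeneous contraction $x_i$ with support in $T_i$ such that
\begin{equation}\label{eq:xi}
(\sigma(x_i^*f_0x_i)\xi\mid\xi)>2 .
\end{equation}
To see this, choose an open bisection $C\subseteq G$ with $T_i\sigma\in\widehat C$. Let $I$ be the ideal of $A$ with spectrum $s(T_i\cap\widehat C)$, and let $X=\overline{\Aa(C)I}$. This is a Hilbert $A$-bimodule whose elements have support in $T_i$, and $X\otimes_\sigma\Hh_\sigma=\Kk_{T_i\sigma}$. The linking algebra of $X$ acts irreducibly on $\Kk_{T_i\sigma}\oplus\Hh_\sigma$. By Kaplansky's density theorem, the vectors $x\otimes\xi$ with $x\in X$ and $\|x\|\le1$ are therefore dense in the unit ball of $\Kk_{T_i\sigma}$. Since $T_i\cdot\sigma\in U$, the element $f_0$ acts on this space as a positive operator of norm greater than $2$. The claim follows.

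Define a contraction $\Theta$ on $C^*_r(\Aa)$ by
\[
\Theta(b)=\frac1N\sum_{i=1}^Nx_i^*bx_i .
\]
It preserves both $J$ and $A$. By \eqref{eq:f0}, the compression of $f-f_0$ to $\Kk_\eta$ is zero whenever $r(\eta)\in U$. As $r(T_i)\subseteq U$, it follows that $E_\rho(\Theta(f))=\rho(\Theta(f_0))$ for all $\rho$. By \eqref{eq:xi} there is an open neighbourhood $\Omega$ of $\sigma$ such that
\begin{equation}\label{eq:big}
\|E_\rho(\Theta(f))\|>2\qquad\text{for all }\rho\in\Omega .
\end{equation}

Suppose that $\widehat B_jD\cap D=\emptyset$, so that $P_Dn_jP_D=0$. Let $Q_i$ be the projection associated with the set $\{\eta\in r^{-1}(V):T_i\eta\notin D\}$. Then $\sum_iQ_i\le\eps N$ by (P1), and $x_i(1-Q_i)=P_Dx_i(1-Q_i)$. So $y_i=x_i^*n_jx_i$ satisfies $y_i=Q_iy_i+(1-Q_i)y_iQ_i$. For unit vectors $\zeta,\zeta'\in\Kk$, the Cauchy--Schwarz inequality now gives
\[
|(\Theta(n_j)\zeta\mid\zeta')|\le\frac{\|n_j\|}{N}\sum_{i=1}^N\big(\|Q_i\zeta'\|+\|Q_i\zeta\|\big)\le2\sqrt\eps\,\|n_j\| .
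\]
For every other $j$, we have $\Theta(n_j)\in M_H$ by (P2). Let $c\in M_H$ be the sum of these latter terms. Then $\|\Theta(f)-c\|<1/2$, and so $\|\Theta(a)-c\|<1$.

Since $\Theta(a)\in J$, equation \eqref{eq:dist} gives $d\in J\cap M_H$ with $\|d-c\|<1$. By \eqref{eq:big}, $\|E_\rho(d)\|>1/2$ for all $\rho\in\Omega$. Hence $E_\rho(d^*d)\neq0$ on the nonmeagre set $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fell}]
Apply Proposition~\ref{prp:powers} to $\widehat G$. Then apply Proposition~\ref{prp:average} to the preimage in $C^*_r(\Aa)$ of a nonzero ideal of $C^*_\ess(\Aa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $H$ from Proposition~\ref{prp:powers}. The dual groupoid of every twist is $G$ itself, so Proposition~\ref{prp:average} gives (b), and (a) is a special case. If $\gamma\in H_u$ and $m\in\Mm_u$ is fixed by $H_u$, then $m\in\Mm_u\cap\Mm_{r(\gamma)}$. Since $\go$ is Hausdorff, this forces $r(\gamma)=u$. Thus $H\subseteq\Iso(G)^\circ$.

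It remains to prove generic amenability. Let $B_1,\dots,B_k\subseteq H$ be open bisections, let $V\subseteq\bigcap_js(B_j)$ be nonempty and open, and let $\eps>0$. Each $B_j$ permutes the set $r^{-1}(V)$. For $u\in V$, an $H_u$-invariant element of $\Mm_u$ is a mean on this set that is invariant under these permutations. Day's convexity argument then gives a finitely supported probability measure $\mu$ on $r^{-1}(V)$ satisfying \eqref{eq:reiter}. The sets $H_{r(\eta)}\eta$ partition $r^{-1}(V)$, and each is invariant under every $B_j$. So the normalised restriction of $\mu$ to one of them also satisfies \eqref{eq:reiter}. Right translation by $\eta^{-1}$ carries it to a measure on $H_{r(\eta)}$, with $r(\eta)\in V$, as required.
\end{proof}

For a discrete group $\Gamma$, the subgroup can be read off from any \emph{boundary}, that is, from any minimal strongly proximal compact Hausdorff $\Gamma$-space. We write $\Gamma_y^\circ$ for the group of elements that fix a neighbourhood of $y$ pointwise. When $\Gamma^\circ_y$ is trivial, the next result is the simplicity criterion of \cite{KK}.

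\begin{cor}\label{cor:group}
Let $Z$ be a boundary of a discrete group $\Gamma$ and let $y\in Z$. Then $C^*_r(\Gamma_y^\circ,\omega)$ detects ideals in $C^*_r(\Gamma,\omega)$ for every circle-valued $2$-cocycle $\omega$. In particular, if $Z$ is the Furstenberg boundary, then the nuclear subalgebra $C^*(\Gamma_y)$ detects ideals in $C^*_r(\Gamma)$.
\end{cor}

\begin{proof}
By Proposition~\ref{prp:average}, it is enough to check the Powers property relative to $\Gamma^\circ_y$. Fix $g_1,\dots,g_k\in\Gamma$ and $0<\eps<1/2$. Choose a nonempty open $W\subseteq Z$ such that each $g_j$ either fixes $W$ pointwise or satisfies $g_jW\cap W=\emptyset$. Choose a positive $f\in C(Z)$ of norm $1$ supported in $W$. Every probability measure on $Z$ has a translate $\nu$ with $\nu(f)>1-\eps$. The minimax argument of Lemma~\ref{lem:boundary} therefore gives $t_1,\dots,t_N\in\Gamma$ with $\#\{i:t_iz\notin W\}\le\eps N$ for all $z\in Z$.

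Discard those $i$ with $t_iy\notin W$, and put $D=\{g:gy\in W\}$. Then (P1) holds with $2\eps$ in place of $\eps$. If $g_jW\cap W=\emptyset$, then $g_jD\cap D=\emptyset$. Otherwise $t_i^{-1}g_jt_i$ fixes the neighbourhood $t_i^{-1}W$ of $y$ pointwise, so (P2) holds. The last assertion follows because stabilisers in the Furstenberg boundary are amenable \cite{BKKO}.
\end{proof}

To pass from $\widehat\Gamma$ back to $\Gamma$ in Theorem~\ref{thm:fell}, we use the following observation.

\begin{lemma}\label{lem:cocycle}
Let $G$ be an \'etale groupoid, let $H\subseteq G$ have local invariant means, and let $\kappa:G\to\Gamma$ be a continuous cocycle into a discrete group. Then each $\kappa(H_u)$ generates an amenable subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
Let $m\in\Mm_u$ be fixed by $H_u$. Each $\gamma\in H_u$ lies in an open bisection on which $\kappa$ is constant, so $\kappa(\gamma)\kappa_*m=\kappa_*(\gamma m)=\kappa_*m$. A subgroup of $\Gamma$ that fixes a mean on $\Gamma$ under left translation is amenable.
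\end{proof}

\begin{cor}\label{cor:crossed}
Let $\Aa$ be a Fell bundle over a discrete group $\Gamma$, with unit fibre $A$. Every nonzero ideal of $C^*_r(\Aa)$ has nonzero intersection with $C^*_r(\Aa|_\Lambda)$ for some finitely generated amenable subgroup $\Lambda$. If $A$ is prime, then there is a single amenable subgroup $\Lambda$ such that $C^*_r(\Aa|_\Lambda)$ detects ideals.
\end{cor}

\begin{proof}
Take $H\subseteq\widehat\Gamma$ from Theorem~\ref{thm:fell}, and consider the open sets $O_g=\{\rho:(g,\rho)\in H\}$. By Lemma~\ref{lem:cocycle}, a set $F\subseteq\Gamma$ generates an amenable group whenever $\bigcap_{g\in F}O_g\neq\emptyset$.

Let $J$ be a nonzero ideal. Choose a positive $d\in J\cap M_H$ with $\|E(d)\|>2$. Choose a finite sum $c=\sum_{g\in F}c_g$, where $c_g\in A_g$ has support in $H$, with $\|c-d\|<1$. The open set $\{\rho:\|\rho(E(c))\|>1\}$ is nonempty. Shrink it to a nonempty open set $\Omega$ that is contained in, or disjoint from, each $O_g$ with $g\in F$. The elements $g\in F$ with $\Omega\subseteq O_g$ generate an amenable group $\Lambda$. The ideal of $A$ with spectrum $\Omega$ contains a contraction $h$ with $\|E(c)h\|>1$. If $\Omega\cap O_g=\emptyset$, then $c_gh=0$. So $ch\in C^*_r(\Aa|_\Lambda)$ and $\|ch\|>1>\|ch-dh\|$. Now \eqref{eq:dist} gives $J\cap C^*_r(\Aa|_\Lambda)\neq0$.

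If $A$ is prime, then any finitely many nonempty open subsets of $\widehat A$ have a common point. So the group $\Lambda$ generated by $\{g:O_g\ne\emptyset\}$ is amenable, and $M_H\subseteq C^*_r(\Aa|_\Lambda)$.
\end{proof}

\begin{remark}
Corollary~\ref{cor:crossed} covers all reduced crossed products by discrete groups, including twisted and partial ones. Austad and Raum \cite{AR} say that an action has the \emph{$\ell^1$-ideal intersection property} if every nonzero ideal of the reduced crossed product meets the $\ell^1$-crossed product. By the corollary, an action has this property as soon as its restrictions to finitely generated amenable subgroups do. They prove in \cite[Theorem~B]{AR} that every action of a virtually polycyclic group on a locally compact Hausdorff space has the property. The same is therefore true of every group whose finitely generated amenable subgroups are virtually polycyclic. This removes from \cite[Theorem~C]{AR} both the hypothesis on Furstenberg subgroups and the bound on Hirsch length.
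\end{remark}

\section{Amenability, nuclearity and separation of ideals}\label{sec:amenable}

Stabilisers in the Furstenberg boundary of a groupoid need not be amenable, as was discovered in \cite{KKLRU}. That does not by itself rule out an amenable choice of $H$ in Theorem~\ref{thm:main}. We first give two conditions under which our $H$ is amenable, and then show that in general no choice is.

\begin{thm}\label{thm:amenable}
Let $G$ be a locally compact Hausdorff \'etale groupoid, and let $H$ be the subgroupoid constructed in the proof of Theorem~\ref{thm:main}. Assume one of the following:
\begin{enumerate}
\item there is a continuous cocycle from $G$ into a discrete group whose restriction to each isotropy group has amenable kernel;
\item $C^*_r(G)$ is exact.
\end{enumerate}
Then $H$ is an amenable bundle of amenable groups. So $C^*_r(H)=C^*(H)$ is a nuclear subalgebra that detects ideals in $C^*_r(G)$.
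\end{thm}

Condition (a) holds for the groupoid of any action or partial action of a discrete group.

\begin{proof}
Fix $u\in\go$. We first show that $\Lambda=H_u$ is amenable. Under (a) this follows from Lemma~\ref{lem:cocycle}.

Assume (b). Then $M=C^*_r(H)$ is exact, and hence locally reflexive. Consequently $(M/I)\otimes D=(M\otimes D)/(I\otimes D)$ for every ideal $I$ of $M$ and every $C^*$-algebra $D$, where $\otimes$ is the minimal tensor product \cite[Chapter~9]{BO}. Let $L:M\to C^*_r(\Lambda)$ be the regular representation at $u$, and let $I=\ker L$.

Choose an open bisection $B_\alpha\subseteq H$ through each $\alpha\in\Lambda$. Generic amenability gives a net $v_i\to u$ and probability measures $\mu_i$ on $H_{v_i}$ such that $\|B_\alpha\mu_i-\mu_i\|_1\to0$ for every $\alpha$. The unit vector $\sum_\beta\mu_i(\beta)^{1/2}\delta_\beta\otimes\delta_\beta$ in $\ell^2(H_{v_i})\otimes\ell^2(H_{v_i})$ defines a state $\omega_i$ of $M\otimes M$. For $f,g\in C_c(H)$ we have
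\[
\omega_i(f\otimes g)=\sum_{\beta\in H_{v_i}}f(\beta)g(\beta)\,\big((\beta\mu_i)^{1/2}\mid\mu_i^{1/2}\big)\longrightarrow\sum_{\alpha\in\Lambda}f(\alpha)g(\alpha).
\]
Here we used that, over a small neighbourhood of $u$, the support of $f$ is covered by finitely many pairwise disjoint $B_\alpha$. So there is a state $\omega$ of $M\otimes M$ with
\[
\omega(a\otimes b)=\sum_{\alpha\in\Lambda}(L(a)\delta_u)(\alpha)\,(L(b)\delta_u)(\alpha).
\]
It vanishes on $I\otimes M$ and on $M\otimes I$. Applying the identity above in each variable, we see that $\omega$ descends to a state of $C^*_r(\Lambda)\otimes C^*_r(\Lambda)$. This state takes the value $1$ on every $\lambda_\alpha\otimes\lambda_\alpha$. Since $\lambda\otimes\lambda$ is a multiple of the regular representation $\lambda$, the group $\Lambda$ is amenable.

Now let $K\subseteq H$ be compact and let $\eps>0$. Since every fibre is amenable, the construction following \eqref{eq:reiter} gives, near each unit, a continuous field of finitely supported probability measures that the elements of $K$ move by less than $\eps$. As $H$ is a group bundle, this estimate is preserved when the fields are glued with a partition of unity. So $H$ is amenable, and the final assertion follows from \cite[Section~5.6]{BO} and Theorem~\ref{thm:main}.
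\end{proof}

Our first example is a group bundle in which amenable fibres converge to nonamenable ones, as in \cite{HLS}. The locally nilpotent groups in it are modelled on those used by Olshanskii, Osin and Sapir \cite{OOS}. We iterate the construction so that no subgroupoid that detects ideals can avoid the bad fibres.

\begin{example}\label{ex:nonamenable}
\emph{There is a second-countable Hausdorff \'etale group bundle $G$ over the Cantor set with the following property. If $H\subseteq G$ is an open subgroupoid and $C^*_r(H)$ detects ideals in $C^*_r(G)$, then $H_x$ contains a nonabelian free group for a dense set of $x$.} In particular, $H$ is not amenable and $C^*_r(H)$ is not nuclear.

Let $X=\{0,1\}^{\mathbf N}$ and fix $x=(x_1,x_2,\dots)\in X$. Let $\Gamma$ be a group with a finite generating set and the associated left-invariant word metric $d$. In the free unital $\mathbf Q$-algebra on $\{t_g:g\in\Gamma\}$, call a monomial $t_{g_0}t_{g_1}\cdots t_{g_l}$ with $l\ge1$ \emph{forbidden} if
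\[
\operatorname{diam}\{g_0,\dots,g_l\}\le x_1+\dots+x_l .
\]
The quotient by the ideal that the forbidden monomials generate is graded, and the monomials with no forbidden subword form a basis of it. In this quotient $t_g^2=0$, so $1+t_g$ has inverse $1-t_g$. Let $V_x(\Gamma)$ be the group generated by the elements $1+t_g$. The group $\Gamma$ acts on it by left translation of the indices. Define
\[
\Gamma^x_1=\langle a_1\rangle\cong\mathbf Z,\qquad\Gamma^x_{n+1}=V_x(\Gamma^x_n)\rtimes\Gamma^x_n,\qquad\Gamma^x=\bigcup_n\Gamma^x_n,
\]
where $\Gamma^x_{n+1}$ has the generators $a_1,\dots,a_n$ and $a_{n+1}=1+t_e\neq1$. Let $\pi_n:\Gamma^x\to\Gamma^x_n$ be the retraction that kills $a_k$ for $k>n$. We need four facts.

(1) \emph{$\Gamma^x$ is torsion free.} If $1+w\in V_x(\Gamma)$ with $w\ne0$, and $k\ge1$, then the lowest-degree part of $(1+w)^k-1$ is $k$ times that of $w$. So $V_x(\Gamma)$ is torsion free, and (1) follows by induction.

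(2) \emph{For each word $w$ in the $a_n^{\pm1}$, the set of $x$ for which $w=e$ in $\Gamma^x$ is clopen.} A word in $a_1,\dots,a_{n+1}$ can be rewritten, independently of $x$, as $(1\pm t_{g_1})\cdots(1\pm t_{g_k})g$, where $g$ and the $g_i$ are words in $a_1,\dots,a_n$. Whether it is trivial is determined by whether $g$ is trivial, by $x_1,\dots,x_k$, and by the distances $d(g_i,g_j)$. Each distance is determined by the triviality or otherwise of finitely many words in $a_1,\dots,a_n$. So (2) follows by induction on $n$.

(3) \emph{If $x$ has infinitely many nonzero entries, then $\Gamma^x$ is amenable.} For finite $S\subseteq\Gamma$, all sufficiently long monomials in $\{t_g:g\in S\}$ are forbidden. So each $V_x(\Gamma)$ is locally nilpotent.

(4) \emph{If $x$ has finitely many nonzero entries, $g\in\Gamma^x_n\setminus\{e\}$ and $h\in\ker\pi_n\setminus\{e\}$, then $\langle g,h\rangle$ contains a nonabelian free group.} Let $m\ge n$ be largest with $\pi_m(h)=e$. Then $v=\pi_{m+1}(h)$ is a nontrivial element of $V_x(\Gamma^x_m)$ and $\pi_{m+1}(g)=g$. It is enough to find a free subgroup in the quotient $\langle g,v\rangle$. Let $S\subseteq\Gamma^x_m$ be a finite set such that $v\in\langle1+t_s:s\in S\rangle$. By (1) there is $k$ with $d(S,g^kS)>\sum_lx_l$. Then no forbidden monomial has indices in both $S$ and $g^kS$.

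By (1) again, a nontrivial reduced word in $v$ and $g^kvg^{-k}$ has the form $(1+w_1)\cdots(1+w_l)$, where the $w_i$ are nonzero, have no constant term, and use indices alternately from $S$ and from $g^kS$. A product of basis monomials taken from $w_1,\dots,w_l$ in turn is again a basis monomial, and it determines its factors. So $w_1\cdots w_l$ is a nonzero combination of monomials with $l$ alternating blocks. All other terms in the expansion have fewer blocks. The word is therefore nontrivial, and (4) is proved.

Let $G=\bigsqcup_{x\in X}\Gamma^x$. Write $w_x$ for the value of a word $w$ in $\Gamma^x$, and take the sets $\{w_x:x\in U\}$, with $U\subseteq X$ open, as a basis for a topology. By (2), $G$ is a second-countable Hausdorff \'etale group bundle. Suppose that $C^*_r(H)$ detects ideals. We claim that for every $n$ and every nonempty clopen $U\subseteq X$, there is $x\in U$ such that $H_x$ contains a nontrivial element of $\ker\pi_n$.

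Suppose not. Let $U_0$ be the dense set of $x\in U$ with infinitely many nonzero entries. For $x\in U_0$, fact (3) shows that the representation of $\Gamma^x$ on $\ell^2(\Gamma^x_n)$ through $\pi_n$ defines a representation $\sigma_x$ of $C^*_r(G)$. The ideal
\[
J=1_UC^*_r(G)\cap\bigcap_{x\in U_0}\ker\sigma_x
\]
contains $1_U(a_{n+1}-1)\ne0$. Our supposition gives $(\sigma_x(b)\delta_e\mid\delta_e)=E(b)(x)$ for all $b\in C^*_r(H)$ and $x\in U_0$. So if $b\in J\cap C^*_r(H)$, then $E(b^*b)$ vanishes on $U_0$ and off $U$, and hence $b=0$. This contradiction proves the claim.

Now fix a nonempty clopen $U$. By the claim, by (2), and because $H$ is open, there are a word $w$ and a nonempty clopen $U_1\subseteq U$ with $e\ne w_x\in H_x$ for all $x\in U_1$. Say that $w$ involves only $a_1,\dots,a_n$. In the same way we find a word $w'$ and a nonempty clopen $U_2\subseteq U_1$ with $e\neq w'_x\in H_x\cap\ker\pi_n$ for all $x\in U_2$. Choose $x\in U_2$ with finitely many nonzero entries. By (4), $H_x$ contains a nonabelian free group.
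\end{example}

By Corollary~\ref{cor:group}, an amenable subgroup distinguishes every nonzero ideal of $C^*_r(\Gamma)$ from the zero ideal. Our last example shows that all amenable subgroups together may fail to distinguish two nonzero ideals. It uses one of Le Boudec's groups \cite{LB}, the Julg--Valette comparison of the edges and vertices of a tree \cite{JV}, and the Steinberg representation.

\begin{example}\label{ex:separation}
\emph{There are a countable exact group $\Gamma$ and ideals $I\subsetneq J$ of $C^*_r(\Gamma)$ such that $I\cap C^*(\Lambda)=J\cap C^*(\Lambda)$ for every amenable subgroup $\Lambda$.}

Take the $3$-regular tree, with vertex set $\mathsf V$ and edge set $\mathsf E$, and colour the edges with three colours so that adjacent edges differ. An automorphism induces a permutation of the colours at each vertex. Let $\Gamma$ be the group of automorphisms that preserve each class of the bipartition of $\mathsf V$ and for which this permutation is even at all but finitely many vertices. An element of $\Gamma$ is specified freely by the image of one vertex within its class, the permutation there, and the finite set of other vertices at which the permutation is odd. So $\Gamma$ is countable and acts transitively on $\mathsf E$. The elements that fix a vertex $v$ and are even outside a given ball about $v$ form a finite group, so vertex stabilisers are locally finite. Thus $\Gamma$ is an amalgamated free product of amenable groups, and it is exact by \cite{Dyk}. As the stabilisers are amenable, the permutation representations $\lambda_{\mathsf V}$ and $\lambda_{\mathsf E}$ extend to $C^*_r(\Gamma)$. Put
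\[
I=\ker(\lambda_{\mathsf V}\oplus\lambda_{\mathsf E})\qquad\text{and}\qquad J=\ker\lambda_{\mathsf V}.
\]

An amenable subgroup $\Lambda$ fixes a vertex, fixes an end, or preserves a line \cite{PV}. In the first two cases, send each edge to its endpoint farther from the fixed vertex or end. In the third, send each edge off the line to its endpoint farther from the line, and send an edge $\{v,w\}$ of the line to $\delta_v+\delta_w$. In every case we obtain a bounded injective $\Lambda$-equivariant operator $\ell^2(\mathsf E)\to\ell^2(\mathsf V)$. By polar decomposition, $\lambda_{\mathsf E}|_\Lambda$ is a subrepresentation of $\lambda_{\mathsf V}|_\Lambda$. Hence $I\cap C^*(\Lambda)=J\cap C^*(\Lambda)$.

Suppose that $I=J$. Then $\lambda_{\mathsf E}$ factors through $\lambda_{\mathsf V}(C^*_r(\Gamma))$. By \cite[2.10.2]{Dix}, there is a unital representation $\sigma$ of $B(\ell^2(\mathsf V))$ on a Hilbert space containing $\ell^2(\mathsf E)$ such that $\sigma(\lambda_{\mathsf V}(g))$ extends $\lambda_{\mathsf E}(g)$ for all $g$. For $f\in\mathsf E$ put
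\[
\xi_f=\sum_{f'\in\mathsf E}(-1/2)^{d(f,f')}\delta_{f'},
\]
where $d$ is the distance between midpoints. Then $\|\xi_f\|^2=3$ and $\lambda_{\mathsf E}(g)\xi_f=\xi_{gf}$. If $v$ is an endpoint of $f$, let $P(v,f)$ be the image under $\sigma$ of the projection onto the vertices on the same side of $f$ as $v$. Put $c(v,f)=\|P(v,f)\xi_f\|^2$.

Fix a vertex $v$ with edges $f_k=\{v,w_k\}$, $k=1,2,3$. Then
\begin{equation}\label{eq:harmonic}
\xi_{f_1}+\xi_{f_2}+\xi_{f_3}=0,
\end{equation}
because the distances from any edge to $f_1,f_2,f_3$ are $n,n+1,n+1$ in some order. Let $P_k=P(w_k,f_k)$, and let $P_0$ be the image under $\sigma$ of the projection onto $\mathbf C\delta_v$. Let $\{i,j,k\}=\{1,2,3\}$. The element of $\Gamma$ that fixes $v$, exchanges $f_i$ and $f_j$, and is even at all other vertices, fixes every vertex on the $w_k$ side of $f_k$. So $P_k\xi_{f_i}=P_k\xi_{f_j}$ and $P_0\xi_{f_i}=P_0\xi_{f_j}$. With \eqref{eq:harmonic} this gives $P_0\xi_{f_i}=0$ and $P_k\xi_{f_i}=-\frac12P_k\xi_{f_k}$. Since $P(v,f_1)=P_0+P_2+P_3$, we obtain
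\[
c(v,f_1)=\tfrac14\big(c(w_2,f_2)+c(w_3,f_3)\big).
\]
Thus $\sup c\le\frac12\sup c$, and so the bounded nonnegative function $c$ is zero. But $c(v,f)+c(w,f)=3$ for every edge $f=\{v,w\}$. This contradiction shows that $I\ne J$.
\end{example}

\end{document}
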